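\documentclass{elsarticle}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemat}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{qu}{Question}

\title{The critical exponents of hyperbolic Kazhdan groups are the lower semicomputable numbers $p>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Every countable group $G$ with Kazhdan's property $(T)$ has a critical exponent $p_G\in(2,\infty]$: it has the fixed point property $FL_q$ exactly for $q<p_G$. For an infinite hyperbolic group this exponent is finite, and it does not exceed the conformal dimension of the boundary.

We determine which numbers occur. A real number $p>2$ is the critical exponent of a hyperbolic group if and only if it is the critical exponent of a finitely presented group, and if and only if it is the limit of an increasing computable sequence of rationals. Each such $p$ is attained by hyperbolic groups of arbitrarily large conformal dimension. In particular, the critical exponent of a hyperbolic Kazhdan group can be arbitrarily close to $2$, and it can be a non-computable number.
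\end{abstract}
\begin{keyword}
property $FL_p$, Kazhdan's property $(T)$, affine isometric action, hyperbolic group, conformal dimension, computability.
\end{keyword}
\maketitle

\section{Introduction}

A countable group has Kazhdan's property $(T)$ precisely when all its isometric actions on Hilbert spaces have fixed points. Bader, Furman, Gelander and Monod \cite{BFGM} began the systematic study of the same condition for $L_q$-spaces, called property $FL_q$. For $1<q\le 2$ it is equivalent to $(T)$. For $q>2$ it is stronger, and it distinguishes Kazhdan groups from one another.

This article concerns the \emph{fixed point spectrum}
$$\mathcal F(G)=\{q\in(1,\infty): G \text{ has property } FL_q\}.$$
Call a real number \emph{lower semicomputable} if it is the limit of an increasing computable sequence of rational numbers. We prove the following.

\begin{thm}\label{main}
For a real number $p>2$ the following conditions are equivalent.
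\begin{enumerate}
\item[(i)] The number $p$ is lower semicomputable.
\item[(ii)] There is a finitely presented group $G$ with $\mathcal F(G)=(1,p)$.
\item[(iii)] There is a hyperbolic group $G$ with $\mathcal F(G)=(1,p)$.
\end{enumerate}
In (iii) the conformal dimension of $\partial G$ can be made larger than any given number.
\end{thm}

Let us review what is known about the spectrum. It is all of $(1,\infty)$ for lattices in simple groups of higher rank \cite{BFGM} and for elementary groups over finitely generated rings \cite{Mi}. By an argument of Fisher and Margulis, the spectrum of a Kazhdan group contains $(1,2+\varepsilon)$ for some $\varepsilon>0$ depending on the group \cite{BFGM}. In the other direction, Pansu \cite{Pa} showed that cocompact lattices in $Sp(n,1)$ fail $FL_q$ for $q>4n+2$. Bourdon and Pajot \cite{BP} showed that a non-elementary hyperbolic group fails $FL_q$ above the conformal dimension of its boundary, and Yu \cite{Yu} constructed proper actions for large $q$. Lower bounds for random groups were obtained in \cite{NS,DM,Op}.

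Chatterji, Dru\c{t}u and Haglund \cite{CDH} asked whether the spectrum is always an interval. The version of this question for $\ell_q$-spaces was treated by Czuro\'n \cite{Cz} and by Lavy and Olivier \cite{LO}. Marrakchi and de la Salle \cite{MS} gave a positive answer in general. Thus a Kazhdan group has $\mathcal F(G)=(1,p_G)$ for a \emph{critical exponent} $p_G\in(2,\infty]$. The problem of finding this number goes back to Gromov \cite[\S 6.$D_3$]{Gr}; see also \cite[Problem 14]{No}. When $p_G$ is finite, the results above give only estimates for it, and they leave the following question open.

\begin{qu}
Which intervals are the fixed point spectra of finitely presented groups, and which are those of hyperbolic groups?
\end{qu}

Theorem \ref{main} answers this question completely. The spectra of finitely presented groups are $\emptyset$, $(1,\infty)$, and the intervals $(1,p)$ with $p>2$ lower semicomputable. The spectra of infinite hyperbolic groups are the same, with $(1,\infty)$ removed. Three consequences are worth noting.
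\begin{itemize}
\item The Fisher--Margulis constant $\varepsilon$ has no positive lower bound, even among hyperbolic groups.
\item The conformal dimension of a hyperbolic Kazhdan group is not bounded by any function of its critical exponent.
\item There is a single hyperbolic Kazhdan group whose critical exponent cannot be computed by any algorithm. Indeed, take $p=2+\sum_{n\in U}4^{-n}$, where $U\subset\mathbb N$ is recursively enumerable but not recursive.
\end{itemize}
Our groups are built for the purpose. The method does not compute the exponent of a group given in advance, such as a lattice in $Sp(n,1)$.

The proof borrows several ideas. Enlarging the stabilizer of an extremal point by strict convexity is a method of Shalom \cite{Sh2}, developed by Mimura \cite{Mi}. Commuting copies of a group inside itself are familiar from Thompson's groups \cite{CFP} and from matrix groups over Leavitt algebras \cite{Le}; the latter also figure in recent work on non-sofic groups. The passage from (ii) to (iii) is an application of the Rips construction of Belegradek and Osin \cite{BO}. The implication from (ii) to (i) is in the spirit of the semidecidability results of \cite{FNT,Oz}, and the form of the answer resembles the theorem of Hochman and Meyerovitch on entropies of shifts of finite type \cite{HM}. Most of the work is in the implication from (i) to (ii).

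\section{Preliminaries}

All $L_q$-spaces are real, and $1<q<\infty$. An \emph{action} always means an action by affine isometries. We write it as $gz=\pi(g)z+b(g)$, where $\pi$ is the linear part and $b(g)=g\cdot 0$.

\subsection{Actions and displacement}

\begin{defi}
A group has property $FL_q$ if each of its actions on an $L_q$-space has a fixed point.
\end{defi}

Ultraproducts and closed sublattices of $L_q$-spaces are $L_q$-spaces. An action of a countable group preserves a separable closed sublattice, so it does not matter whether non-separable spaces are allowed. The invariant vectors of a group of linear isometries form the range of a contractive projection, by the mean ergodic theorem. Hence they also form an $L_q$-space \cite{Tz}.

\begin{thm}[\cite{BFGM,MS}]\label{interval}
If a countable group $G$ has property $(T)$, then $\mathcal F(G)=(1,p_G)$ for some $p_G\in(2,\infty]$. Otherwise $\mathcal F(G)$ is empty.
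\end{thm}

For an action of a group with a finite generating set $S$, put $D(z)=\max_{s\in S}\|sz-z\|$. The next lemma is a standard rescaling argument; compare \cite{Sh1,St}.

\begin{lemat}\label{rescale}
If $G=\langle S\rangle$ fails $FL_q$, then it has an action on an $L_q$-space with $D(0)=1$ and $D(z)\ge 1/2$ for all $z$.
\end{lemat}

\begin{proof}
Take an action without fixed points. For each $n$ there is a point $z_n$ such that $D(z)\ge D(z_n)/2$ whenever $\|z-z_n\|\le nD(z_n)$. Otherwise we could halve $D$ repeatedly and obtain a Cauchy sequence converging to a fixed point. Take $z_n$ as the origin, divide the norm by $D(z_n)$, and pass to an ultraproduct.
\end{proof}

\subsection{Presentations and hyperbolic groups}

We use the following known results.

\begin{thm}[Higman \cite{Hi}]\label{higman}
A finitely generated group with a recursively enumerable set of defining relations embeds in a finitely presented group.
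\end{thm}

\begin{thm}[Stalder \cite{St}]\label{cover}
A finitely generated group with property $FL_q$ is a quotient of a finitely presented group with property $FL_q$.
\end{thm}

\begin{thm}[Belegradek--Osin \cite{BO}]\label{rips}
Let $Q$ be finitely presented and let $\Lambda$ be non-elementary hyperbolic. There is an exact sequence $1\to N\to \widehat G\to Q\to 1$ in which $\widehat G$ is hyperbolic and $N$ is a quotient of $\Lambda$.
\end{thm}

\begin{thm}\label{hyp}
(a) For every $q$ there is a non-elementary hyperbolic group with property $FL_q$ \cite{DM}.

(b) If $G$ is non-elementary hyperbolic and $q$ exceeds the Ahlfors regular conformal dimension of $\partial G$, then $G$ has an action without fixed points whose linear part is the regular representation on $\ell_q(G)$ \cite{BP}.
\end{thm}

\subsection{Elementary groups and Thompson's group}

For a unital ring $R$, let $EL_n(R)$ be the group generated by the elementary matrices $e_{ij}(x)$, where $i\ne j$ and $x\in R$. It is finitely generated if $R$ is finitely generated and $n\ge3$. By Whitehead's lemma, $\mathrm{diag}(ghg^{-1}h^{-1},1_d)\in EL_{2d}(R)$ for all $g,h\in GL_d(R)$.

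\begin{thm}[Mimura \cite{Mi}]\label{mimura}
If $R$ is a finitely generated associative unital ring and $n\ge4$, then $EL_n(R)$ has property $FL_q$ for all $1<q<\infty$.
\end{thm}

The case $q=2$ is due to Ershov and Jaikin-Zapirain \cite{EJ}.

We let Thompson's group $V$ act on $[0,2)$ by right-continuous piecewise affine dyadic bijections. It is finitely presented, and the pointwise stabilizer $V_0$ of $[0,1)$ is isomorphic to $V$ \cite{CFP}.

A finite binary word $w$ determines a dyadic interval $I_w\subset[0,1)$. An \emph{antichain} is a finite set of words none of which is a prefix of another, so that the corresponding intervals are disjoint. Any bijection $w\mapsto w'$ between two antichains is realized by an element of $V$ mapping each $I_w$ affinely onto $I_{w'}$.

\section{Proof of Theorem 1}

We first prove a criterion for property $FL_q$, and then construct a group to which it applies exactly when $q<p$.

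\subsection{A criterion for fixed points}

Suppose that a group $G$ is given together with finitely generated subgroups $M\le K$, a finite subset $T$, and elements $\epsilon\in M$ and $t_0,t_1,k_1,\dots,k_l\in K$. Put $H=\langle M,T\rangle$ and $\sigma_i(h)=t_iht_i^{-1}$. We consider the following conditions.
\begin{enumerate}
\item[(A1)] $G=\langle K,T\rangle$ and $K=\langle M,k_1,\dots,k_l\rangle$.
\item[(A2)] Each $k_j$ commutes with the elements of $T$, and $k_jMk_j^{-1}\subset M$.
\item[(A3)] $\sigma_i(M)\subset M$ and $\sigma_i(H)\subset H$ for $i=0,1$, and $\sigma_0(H)$ commutes with $\sigma_1(H)$.
\item[(A4)] $\epsilon f\epsilon^{-1}=f^{-1}$ for every $f\in T$.
\end{enumerate}

For a word $w=i_1\dots i_k$ put $t_w=t_{i_1}\cdots t_{i_k}$, and let $\sigma_w$ be conjugation by $t_w$. By (A3), the groups $\sigma_w(H)$ with $w$ in an antichain $A$ commute with one another. Therefore
$$\sigma_A(h)=\prod_{w\in A}\sigma_w(h)$$
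is an endomorphism of $H$ which maps $M$ into $M$.

Let $|g|$ be the least number of letters from $T\cup T^{-1}$ in a word over $K\cup T\cup T^{-1}$ representing $g$. This length is subadditive, and multiplication by elements of $K$ on either side does not change it.

\begin{thm}\label{criterion}
Let $q\ge2$. Assume (A1)--(A4), and assume that $K$ has property $FL_q$ while $G$ does not. Then there are $f\in T$ and $c>0$ such that
$$|\sigma_A(f)|\ge c\,(\#A)^{1/q}$$
for every antichain $A$.
\end{thm}

\begin{proof}
Let $S$ consist of $T$ and a finite generating set of $K$. For an action of $G$ define the continuous convex function
$$\mathcal E(z)=\sum_{f\in T}\|fz-z\|^q.$$
Consider all pairs consisting of an action on an $L_q$-space with $D\ge1/2$ everywhere, and a point $z$ fixed by $K$. Such pairs exist by Lemma \ref{rescale}. The infimum of $\mathcal E(z)$ over all pairs is attained: take the ultraproduct of a minimizing sequence, with the points $z$ as origins. Fix a minimizing pair and take its point as the origin. Then $b$ vanishes on $K$, the origin minimizes $\mathcal E$ on $\mathrm{Fix}(K)$, and $b(f)\ne0$ for some $f\in T$.

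\emph{Step 1: the origin minimizes $\mathcal E$ on $\mathrm{Fix}(M)$.} Suppose not. Then for some $e<\mathcal E(0)$ the closed convex set
$$C=\{z\in \mathrm{Fix}(M):\mathcal E(z)\le e\}$$
is non-empty. By (A2), the element $k_j$ preserves $\mathcal E$, and
$$k_j^{-1}\mathrm{Fix}(M)=\mathrm{Fix}(k_j^{-1}Mk_j)\subset \mathrm{Fix}(M).$$
Thus $k_j^{-1}C\subset C$. Since $k_j$ preserves the norm, it fixes the unique point of $C$ of least norm. By (A1) this point is fixed by $K$, which contradicts the choice of the origin.

\emph{Step 2: if $g\in G$ centralizes $H$, then $\pi(g)b(f)=b(f)$ for all $f\in T$.} The point $z=g\cdot0$ is fixed by $M$, and $fz-z=\pi(g)b(f)$. The midpoint $z/2$ is also fixed by $M$. By Step 1,
$$\sum_{f\in T}\Big\|\frac{b(f)+\pi(g)b(f)}2\Big\|^q=\mathcal E(z/2)\ge\sum_{f\in T}\|b(f)\|^q .$$
The claim follows from strict convexity.

\emph{Step 3: the lower bound.} Fix $f\in T$ with $b(f)\ne0$, and an antichain $A$. For $w\in A$ put
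$$\xi_w=b(\sigma_w(f))=\pi(t_w)b(f).$$
If $w'\in A$ is different from $w$, then $t_w^{-1}\sigma_{w'}(f)t_w$ centralizes $H$. By Step 2, the operator $\pi(\sigma_{w'}(f))$ fixes $\xi_w$. The cocycle identity now gives
$$b(\sigma_B(f))=\sum_{w\in B}\xi_w\qquad\text{for all } B\subset A.$$
By (A4), conjugation by $\sigma_B(\epsilon)\in K$ takes $\sigma_A(f)$ to $\sigma_B(f)^{-1}\sigma_{A\setminus B}(f)$. As $K$ fixes the origin, it follows that
$$\|b(\sigma_A(f))\|=\|b(\sigma_{A\setminus B}(f))-b(\sigma_B(f))\|=\Big\|\sum_{w\in A\setminus B}\xi_w-\sum_{w\in B}\xi_w\Big\|.$$
For real numbers $a_w$ and $q\ge2$, the average of $|\sum\pm a_w|^q$ over all signs is at least $(\sum a_w^2)^{q/2}\ge\sum|a_w|^q$. Averaging over $B$ therefore yields
$$\|b(\sigma_A(f))\|^q\ge \#A\cdot\|b(f)\|^q.$$
Finally, $\|b(g)\|\le|g|\max_{f'\in T}\|b(f')\|$ for every $g\in G$, and the theorem follows.
\end{proof}

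\subsection{Construction of a group of isometries}\label{model}

Fix a lower semicomputable number $p>2$ and an integer $r>p$. The number $\theta=2^{p-r}\in(0,1)$ is the limit of a strictly increasing computable sequence of dyadic rationals. Hence there is a computable sequence of binary words $(w(j))_{j\in\mathbb Z}$ such that
\begin{equation}\label{partition}
[0,\theta)=\bigsqcup_{j\in\mathbb Z}I_{w(j)}.
\end{equation}

Let $\Omega=[0,1)^2$ and $X=\Omega\times\{1,\dots,28\}$, with Lebesgue measure. We call the copies of $\Omega$ \emph{sheets}. Let $W$ be the vector space over $\mathbb F_3$ with basis $(\delta_x)_{x\in X}$. We view endomorphisms of $W$ as $28\times28$ matrices whose entries are endomorphisms of the $\mathbb F_3$-vector space with basis $\Omega$.

A \emph{signed transformation} is a map $\delta_x\mapsto\eta(x)\delta_{\tau(x)}$, where $\eta:X\to\{\pm1\}$ is Borel and $\tau$ is a Borel bijection of $X$ preserving the measure class. It also acts isometrically on $L_p(X)$, in the usual way, with the $p$-th root of the Radon--Nikodym derivative as a weight. It is \emph{supported} on a set if it fixes $\delta_x$ for all $x$ outside that set.

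\begin{lemat}\label{envelope}
Let $\mathcal S$ be a finite set of signed transformations, each supported on at most $13$ sheets. There are a finitely generated unital ring $R$, containing the entries of the elements of $\mathcal S$ and of their inverses, and an isometric representation of $EL_{28}(R)$ on an $L_p$-space $E\supset L_p(X)$, with the following properties.
\begin{enumerate}
\item[(a)] If $g\in\mathcal S$ is supported on $d\le13$ sheets, then $g$ belongs to the copy of $EL_{2d+2}(R)$ on any $2d+2$ sheets containing them.
\item[(b)] The signed transformations in $EL_{28}(R)$ act on $L_p(X)$ in the usual way.
\item[(c)] If $k\in EL_{28}(R)$ fixes $\delta_x$ for all $x$ in the support of $f\in L_p(X)$, then $kf=f$.
\end{enumerate}
\end{lemat}

\begin{proof}
Let $g\in\mathcal S$ be supported on a union $U_0$ of $d$ sheets. Cut one more sheet into rectangles $U_i$, $i\in\mathbb Z\setminus\{0\}$. Choose a signed transformation $c$, supported on these $d+1$ sheets, which maps $U_i$ onto $U_{i+1}$ for all $i$. The transformation $h=\prod_{i\ge0}c^igc^{-i}$ is well defined, and $g=hch^{-1}c^{-1}$. Do this for every $g\in\mathcal S$ and each of the finitely many choices of sheets. Let $R$ be generated by the entries of all these $g,h,c$ and of their inverses. Whitehead's lemma gives (a).

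Put $X^\pm=\{\pm\delta_x:x\in X\}$, with half of Lebesgue measure on each of the two copies of $X$. Let $Y\subset W$ be the union of the sets $kX^\pm$ for $k\in EL_{28}(R)$.

Every element of $R$ is a finite sum of operators induced by signed nonsingular partial Borel injections of $\Omega$. Hence, for each $k$, the set $X^\pm\cap k^{-1}X^\pm$ is Borel, and on it $k$ agrees piecewise with finitely many nonsingular injections. The measure classes transported to the sets $kX^\pm$ therefore agree on their intersections. Enumerating the countable group $EL_{28}(R)$ and making these sets disjoint, we obtain a $\sigma$-finite quasi-invariant measure on $Y$ which extends the measure on $X^\pm$.

Let $E=L_p(Y)$, with the associated isometric representation, and identify $L_p(X)$ with the odd functions supported on $X^\pm$. Properties (b) and (c) are immediate.
\end{proof}

We apply the lemma to the following finite list of signed transformations. No signs are changed unless this is stated or needed.

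\smallskip
\noindent(1) Identify the first twelve sheets with $[0,2)\times[0,1)\times\{1,\dots,6\}$, so that the first six correspond to $[0,1)^2\times\{1,\dots,6\}$. Let $V$ act on the first coordinate. We include a finite generating set of $V$ containing elements $t_0,t_1$ which map $[0,1)$ affinely onto its left and right halves. We also include the transformations $t_0',t_1'$ obtained from $t_0,t_1$ by exchanging the two coordinates in every sheet.

\smallskip
\noindent(2) For $7\le j\le28$ choose $j'\ge7$ different from $j$. We include a transformation $k_j$, supported on sheets $6,j,j'$, which maps sheets $6$ and $j$ onto the two halves of sheet $6$, and sheet $j'$ onto the union of sheets $j$ and $j'$.

\smallskip
\noindent(3) We include the change of sign $\epsilon$ on sheet $1$. We also include the transformation $a$, supported on $[0,\theta)\times[0,1)$ in sheet $1$, which maps $I_{w(j)}\times[0,1)$ affinely onto $I_{w(j+1)}\times[0,1)$ for every $j$. These satisfy
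\begin{equation}\label{recursive}
a^j\,t_{w(0)}\epsilon t_{w(0)}^{-1}\,a^{-j}=t_{w(j)}\epsilon t_{w(j)}^{-1}\qquad(j\in\mathbb Z).
\end{equation}

\smallskip
\noindent(4) Let $\Gamma_0$ be the abstract group with generators $t_0,t_1,\epsilon,a$ and relations \eqref{recursive}. By Theorem \ref{higman} it embeds in a finitely presented group $\Gamma$, and we may assume that $\Gamma\neq\Gamma_0$. Induce to $\Gamma$ the signed action of $\Gamma_0$ on the first twelve sheets. The induced space consists of the original space and a $\Gamma_0$-invariant countable union of squares, which we identify with sheet $13$.

Thus $\Gamma$ acts by signed transformations supported on the first thirteen sheets. Each generator $s\in\{t_0,t_1,\epsilon,a\}$ of $\Gamma_0$ acts there as $sz_s$, where $z_s$ is supported on sheet $13$. We include the four transformations $z_s$ and a finite generating set of $\Gamma$.

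\smallskip
\noindent(5) Let $u\in L_p(X)$ be the indicator of sheet $1$, and let $y$ be the indicator of $[0,\theta)\times[0,1)$ in sheet $1$. For $f\in\{u,y\}$ let $h_f$ be a multiple of the indicator of the left half of sheet $2$, chosen so that $\|f/2\pm h_f\|=2$. In each of the pairs
$$(f,t_if),\qquad (f,t_i'f),\qquad (2u,f/2\pm h_f),\qquad (2u,2^{r/p}y)$$
the two functions have the same norm. For the last pair this is the identity $2^r\theta=2^p$. All these functions are step functions on sheets $1$ and $2$ which vanish on a rectangle.

For each pair we include a signed transformation, supported on sheets $1$ and $2$, which takes the first function to the second. To find one, cut the two supports into rectangles of constancy carrying equal $p$-th power integrals, match them affinely with the appropriate signs, and map the complement of one support onto the complement of the other.

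\smallskip
Let $R$ and $E$ be given by Lemma \ref{envelope}. Put $\overline K=EL_{28}(R)$, and let $\overline M=EL_6(R)$ be the subgroup on the first six sheets. Then $\overline K$ contains all the listed transformations, and $\overline M$ contains $\epsilon$ and those listed in (5). Regard $u$ and $y$ as translations of $E$, and define
$$T=\{u,y\},\qquad \overline G=\langle\overline K,T\rangle\le E\rtimes\overline K .$$
From now on we use multiplicative notation, so $u^2$ is the translation by $2u$. The action of $\overline G$ on $E$ has no fixed point, since $u$ has none.

Besides (A1)--(A4) we need the following conditions. In them $\sigma_i'$ is conjugation by $t_i'$, and for $h\in H$ we write
$$\phi(h)=\sigma_0(h)\sigma_1(h),\qquad \rho(h)=\sigma_0'(h)\sigma_1'(h).$$
\begin{enumerate}
\item[(B1)] The chosen generators define a homomorphism $V\to K$, and the image of $V_0$ centralizes $H$.
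\item[(B2)] The maps $\sigma_0',\sigma_1'$ satisfy (A3), and $\sigma_i\sigma_j'=\sigma_j'\sigma_i$ on $H$ for all $i,j$.
\item[(B3)] $\phi(\epsilon)=\rho(\epsilon)=\epsilon$ and $\phi(u)=\rho(u)$.
\item[(B4)] The element $\rho^r(y)$ is an $M$-conjugate of $u^2$. Each of $u$ and $y$ is a product of two $M$-conjugates of $u^2$.
\item[(B5)] The elements $a$ and $\sigma_{w(0)}(\epsilon)$ commute with $y^{-1}u$.
\item[(B6)] The chosen generators define a homomorphism $\Gamma\to K$ sending $s$ to $sz_s$ for $s\in\{t_0,t_1,\epsilon,a\}$. Each $z_s$ commutes with $H$ and with $t_0,t_1,\epsilon,a$.
\end{enumerate}

\begin{lemat}\label{verify}
The group $\overline G$, with $K=\overline K$ and $M=\overline M$, satisfies (A1)--(A4) and (B1)--(B6).
\end{lemat}

\begin{proof}
If a listed transformation $g$ maps sheet $i$ into sheet $i'$ and sheet $j$ into sheet $j'\ne i'$, then
$$g\,e_{ij}(x)\,g^{-1}=e_{i'j'}\big(g_{i'i}\,x\,(g^{-1})_{jj'}\big).$$
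Hence $t_i$, $t_i'$ and $k_j$ conjugate $\overline M$ into itself. Moreover $k_j$ conjugates $e_{1j}(R)$ and $e_{j1}(R)$ into $\overline M$. The groups $e_{1j}(R)$ and $e_{j1}(R)$, $2\le j\le28$, generate $\overline K$. This gives (A1) and (A2). By (5), the elements $\sigma_i(f)$ and $\sigma_i'(f)$ are $\overline M$-conjugates of $f$ for $f\in T$. So $\sigma_i$ and $\sigma_i'$ map $H$ into itself.

Say that an element of $\overline G$ \emph{lives on} $U\subset X$ if it is a product of translations by functions supported in $U$ and of matrices which preserve the span of $\{\delta_x:x\in U\}$ and fix the other basis vectors. By Lemma \ref{envelope}(c), elements living on disjoint sets commute.

The group $H$ lives on the first six sheets. The groups $\sigma_0(H),\sigma_1(H)$ live on their left and right halves, and $\sigma_0'(H),\sigma_1'(H)$ on their lower and upper halves. The group $V_0$, the elements $z_s$ and the elements $(t_it_j')^{-1}t_j't_i$ live outside the first six sheets. The element $y^{-1}u$ lives on $[\theta,1)\times[0,1)$ in sheet $1$. Together with (4), this proves (A3), (B1), (B2), (B5) and (B6).

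Condition (A4) and the identities for $\epsilon$ are clear. Both $\phi(u)$ and $\rho(u)$ are the translation by $2^{1/p}u$, which gives (B3). The element $\rho^r(y)$ is the translation by $2^{r/p}y$, so (B4) follows from (5).
\end{proof}

\subsection{Construction of a finitely presented group}\label{fp}

By Theorems \ref{mimura} and \ref{cover}, there is a finitely presented group $K_1$ with property $FL_p$ which maps onto $\overline K$. Lift to $K_1$ the listed transformations and a finite generating set of $\overline M$ containing $\epsilon$. We keep the same names for the lifts. The free product of $K_1$ with the free group on $u,y$ maps onto $\overline G$. In any quotient of this free product, let $K$ be the image of $K_1$ and let $M$ be generated by the lifted generators of $\overline M$.

The groups $K,M,H,V_0$ are finitely generated, and $V$ and $\Gamma$ are finitely presented. Therefore each of (A1)--(A4) and (B1)--(B6) follows from finitely many equations between words. By Lemma \ref{verify} these equations can be chosen to hold in $\overline G$. For instance, the inclusion $\sigma_0(H)\subset H$ is imposed by expressing the image of each generator of $H$ as a word in those generators.

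Let $G$ be the quotient of the free product by all these equations. Then:
\begin{itemize}
\item $G$ is finitely presented and satisfies (A1)--(A4) and (B1)--(B6);
\item its subgroup $K$ has property $FL_q$ for all $q\le p$, by Theorem \ref{interval};
\item $G$ maps onto $\overline G$, so it fails $FL_p$.
\end{itemize}

Theorem \ref{main} now reduces to the following two statements.

\begin{thm}\label{growth}
Let $\alpha>1/p$. There is a constant $C$ such that in the group $G$ we have
$$|\sigma_A(f)|\le C\,(\#A)^{\alpha}$$
for all $f\in T$ and all antichains $A$.
\end{thm}

\begin{thm}\label{enumerable}
For every finitely presented group $Q$, the set of rational numbers $q>2$ in $\mathcal F(Q)$ is recursively enumerable.
\end{thm}

We deduce Theorem \ref{main} first, and prove these two statements afterwards.

\subsection{Proof of Theorem 1}

(i)$\Rightarrow$(ii). Let $G$ be the group of Section \ref{fp} and let $2\le q<p$. Choose $\alpha$ with $1/p<\alpha<1/q$. If $G$ failed $FL_q$, Theorems \ref{criterion} and \ref{growth} would contradict each other for large antichains. So $G$ has $FL_q$ for $2\le q<p$, and it fails $FL_p$. By Theorem \ref{interval}, $\mathcal F(G)=(1,p)$.

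(ii)$\Rightarrow$(iii). Let $Q$ be finitely presented with $\mathcal F(Q)=(1,p)$, and let $P>p$. We use the following observation: if a normal subgroup $N$ of a group has $FL_q$, then the group has $FL_q$ if and only if its quotient by $N$ does. Indeed, for any action the set $\mathrm{Fix}(N)$ is an invariant affine subspace isometric to an $L_q$-space.

In particular, replacing $Q$ by $Q\times SL_4(\mathbb Z)$ does not change the spectrum, so we may assume that $Q$ is not hyperbolic. By Theorem \ref{hyp}(a), choose a non-elementary hyperbolic group $\Lambda$ with property $FL_P$. Let $1\to N\to\widehat G\to Q\to1$ be given by Theorem \ref{rips}. The group $N$ has $FL_q$ for all $q\le P$. The observation and Theorem \ref{interval} give $\mathcal F(\widehat G)=(1,p)$.

Since $Q$ is not hyperbolic, $N$ is infinite. So it has no non-zero invariant vector in $\ell_P(\widehat G)$. In any action of $\widehat G$ with this linear part, $N$ has exactly one fixed point, and this point is fixed by $\widehat G$. By Theorem \ref{hyp}(b), the conformal dimension of $\partial\widehat G$ is at least $P$.

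(iii)$\Rightarrow$(i). Hyperbolic groups are finitely presented. By Theorem \ref{enumerable}, the rational numbers in $(2,p)$ can be enumerated by an algorithm. Their successive maxima form an increasing computable sequence converging to $p$. \qed

\subsection{Proof of Theorem \ref{growth}}

All computations take place in $G$. We begin by recovering infinitely many relations from (B5) and (B6).

\begin{lemat}\label{commute}
For every $j\in\mathbb Z$, the element $\sigma_{w(j)}(\epsilon)$ commutes with $y^{-1}u$.
\end{lemat}

\begin{proof}
Write the $j$-th relation \eqref{recursive} as $\omega(t_0,t_1,\epsilon,a)=1$. It holds in $\Gamma$. By (B6),
$$\omega(t_0,t_1,\epsilon,a)\;\omega(z_{t_0},z_{t_1},z_\epsilon,z_a)=1$$
in $G$, and the second factor centralizes $H$. Thus $\sigma_{w(j)}(\epsilon)$ differs from $a^j\sigma_{w(0)}(\epsilon)a^{-j}$ by an element centralizing $H$. Now apply (B5).
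\end{proof}

For $h\in H$, the length $|\sigma_A(h)|$ depends only on $\#A$. To see this, let $w\mapsto w'$ be a bijection between antichains $A$ and $A'$, realized by $v\in V$. Then $t_{w'}^{-1}vt_w\in V_0$ for each $w\in A$. By (B1), the image of $v$ in $K$ conjugates $\sigma_A(h)$ to $\sigma_{A'}(h)$.

Put $F(N)=|\sigma_A(u^2)|$ for $\#A=N$. This function is subadditive, and $F(0)=0$. Since $\sigma_A$ is an endomorphism of $H$ preserving $M$, condition (B4) gives
\begin{equation}\label{reduce}
|\sigma_A(f)|\le 2F(\#A)\qquad(f\in T).
\end{equation}
It remains to estimate $F$.

Let $I$ be a union of finitely many of the intervals $I_{w(j)}$. Choose $k\ge r$ at least as large as the lengths of the corresponding words. Let $B$ be the set of words $w$ of length $k$ with $I_w\subset I$, and put
$$m=\#B,\qquad n=2^{k-r}.$$
The ratio $m/n$ is $2^r$ times the length of $I$. By \eqref{partition} it can be made arbitrarily close to $2^r\theta=2^p$. We choose $I$ so that
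\begin{equation}\label{ratio}
m/n\ge2^{1/\alpha}.
\end{equation}

Put $\epsilon_I=\sigma_B(\epsilon)\in M$. As $\phi(\epsilon)=\epsilon$, this element is the product of the $\sigma_{w(j)}(\epsilon)$ with $I_{w(j)}\subset I$. By Lemma \ref{commute} it commutes with $y^{-1}u$, and therefore
\begin{equation}\label{commutator}
u\epsilon_Iu^{-1}\epsilon_I^{-1}=y\epsilon_Iy^{-1}\epsilon_I^{-1}.
\end{equation}

We apply $\rho^k$ to this identity. By (B2), $\rho$ is an endomorphism of $H$ which preserves $M$ and commutes with $\sigma_0$ and $\sigma_1$. By (B3) it follows that $\rho(\epsilon_I)=\epsilon_I$, and that $\rho^i(u)=\phi^i(u)$ for all $i$. The element $\phi^k(u)$ is the product of the $\sigma_w(u)$ over all words of length $k$. Using (A4), the left side of \eqref{commutator} becomes
$$\prod_{w\in B}\sigma_w(u\epsilon u^{-1}\epsilon^{-1})=\sigma_B(u^2).$$
By (B4), the element $\rho^k(y)$ is an $M$-conjugate of $\rho^{k-r}(u^2)=\phi^{k-r}(u^2)$. We conclude that
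\begin{equation}\label{key}
\sigma_B(u^2)=\mu_1\,\phi^{k-r}(u^2)\,\mu_1^{-1}\cdot\mu_2\,\phi^{k-r}(u^2)^{-1}\mu_2^{-1}
\end{equation}
for some $\mu_1,\mu_2\in M$.

Now apply $\sigma_A$ to \eqref{key}, where $\#A=N$. The map $\sigma_A\sigma_B$ is associated with an antichain of size $mN$, and $\sigma_A\phi^{k-r}$ with an antichain of size $nN$. Hence
$$F(mN)\le2F(nN)\qquad\text{for all }N.$$
Let $F^*(t)=\max\{F(N):0\le N\le t\}$. Division with remainder by $m$ and subadditivity give
$$F^*(t)\le2F^*(nt/m)+mF(1).$$
Also $F^*(t)=0$ for $t<1$. By \eqref{ratio}, starting from $t\ge1$ the argument falls below $1$ after at most $\alpha\log_2t+1$ iterations. Thus $F^*(t)\le2mF(1)\,t^\alpha$. Together with \eqref{reduce}, this proves the theorem. \qed

\subsection{Proof of Theorem \ref{enumerable}}

Let $Q=\langle S\mid\mathcal R\rangle$ be a finite presentation, let $\mathbb F_S$ be the free group on $S$, and let $q>2$ be rational. We express the failure of $FL_q$ by a countable system of conditions.

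Introduce an unknown $v_g$ for every $g\in\mathbb F_S$. A \emph{term} is an expression built from the differences $v_g-v_h$ by rational linear combinations and absolute values. The group $\mathbb F_S$ acts on terms by left multiplication of the indices. Terms can be evaluated when the unknowns take values in an $L_q$-space. Let $\Sigma_q$ consist of the following conditions, for all $g,h\in\mathbb F_S$, $\omega\in\mathcal R$, $s\in S$ and all terms $\tau$:
$$\|v_{g\omega h}-v_{gh}\|=0,\qquad \|v_g-v_1\|\le \mathrm{length}(g),\qquad\|s\tau\|=\|\tau\|,$$
$$\max_{s'\in S}\|s'\tau+(v_{s'}-v_1)-\tau\|\ge1/2 .$$
Only differences of the unknowns occur, so we may always normalize a solution by $v_1=0$.

\begin{lemat}\label{system}
The system $\Sigma_q$ has a solution in some $L_q$-space if and only if $Q$ fails $FL_q$.
\end{lemat}

\begin{proof}
Given a solution, the closure of the set of values of terms is a closed sublattice, hence an $L_q$-space. The rule $\tau\mapsto s\tau$ defines a surjective linear isometry $\pi(s)$ of it. The affine isometry $z\mapsto\pi(s)z+v_s$ sends $v_g$ to $v_{sg}$. By the first condition, these isometries define an action of $Q$. By the last condition, this action has no fixed point.

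Conversely, suppose that $Q$ fails $FL_q$. Take the action of Lemma \ref{rescale}, restricted to a separable invariant sublattice $L_q(Z)$. Since $q\ne2$, the Banach--Lamperti theorem shows that the linear part comes from a nonsingular action on $Z$ and a cocycle of signs. It is therefore the odd part of a representation by lattice isometries on $L_q(Z\times\{\pm1\})$. Put $v_g=b(g)$, regarded as an odd function. Lattice isometries commute with the evaluation of terms, so the first three conditions hold. The projection onto odd functions is contractive and equivariant, so the bound $D\ge1/2$ persists on the larger space. This gives the last condition.
\end{proof}

The whole system $\Sigma_q$ has a solution if and only if each finite subsystem has one. Indeed, the second condition bounds each unknown, so we can take an ultraproduct of solutions of larger and larger subsystems.

We claim that solvability of a finite subsystem is decidable. Such a subsystem involves only the numbers $\|\tau_i\|^q$ for finitely many terms $\tau_1,\dots,\tau_N$, in $d$ unknowns, say. Consider the set
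$$\mathcal C=\{(|\tau_1(x)|^q,\dots,|\tau_N(x)|^q):x\in\mathbb R^d\}\subset\mathbb R^N,$$
which is invariant under multiplication by non-negative scalars. For any values of the unknowns in an $L_q$-space, the vector $(\|\tau_i\|^q)_{i\le N}$ is the integral of a function with values in $\mathcal C$. As the dimension is finite, it lies in the convex cone generated by $\mathcal C$. By Carath\'eodory's theorem it is a sum of $N$ elements of $\mathcal C$.

So the subsystem has a solution in some $L_q$-space if and only if it has one in $\ell_q^N$. For rational $q$ the latter is a first-order statement about the ordered field of real numbers, and it is decidable by Tarski's theorem. This proves the claim.

By Lemma \ref{system}, the group $Q$ has $FL_q$ exactly when some finite subsystem of $\Sigma_q$ has no solution. Testing all pairs consisting of a rational $q>2$ and a finite subsystem of $\Sigma_q$, we enumerate the rational numbers $q>2$ in $\mathcal F(Q)$. \qed

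\end{document}
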